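\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}

\title{A Sharp Phase Transition for the Long Range Interchange Process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the interchange process on $\Z^d$ with heavy tailed swap rates has a unique critical time. The result holds in every dimension $d\ge1$. It applies to rates proportional to $(R+\|x-y\|_2)^{-s}$ with $s\in(d,13d/12)$ and $R$ large, and to the pure power law $\|x-y\|_2^{-s}$ with $s$ close to $d$. All cycles are finite at times $\beta\le\beta_c$, and infinite cycles exist at each time $\beta>\beta_c$. The same argument shows that the expected cycle length, the critical tail and the density of infinite cycles have mean-field exponents. No monotonicity or correlation inequality is used.
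\end{abstract}

\maketitle

\section{Introduction}

Random permutations generated by transpositions along the edges of a graph connect card shuffling, percolation and quantum statistical mechanics. The basic example is the interchange process. A particle sits at each vertex, and the two particles on an edge are swapped whenever the Poisson clock of that edge rings. T\'oth \cite{Toth} related the cycles of the resulting permutation to the quantum Heisenberg ferromagnet. His conjecture is that on $\Z^d$, $d\ge3$, infinite cycles are present after a critical time $\beta_c$. Two questions are involved: do infinite cycles appear at all, and do they appear once and for all? For percolation the second question is trivial. Here it is not, because a new transposition may cut a cycle as well as join two.

A good deal is known about the first question. Angel \cite{Angel} found infinite cycles on regular trees; Poudevigne \cite{Poud} and Klippel \cite{Klippel} found macroscopic cycles and loops on sparse random graphs; and Elboim and Sly \cite{ES} proved that there are infinite cycles on $\Z^d$ at all large times when $d\ge5$. For the ferromagnet itself, a recent preprint \cite{OAI} proves spontaneous magnetization at low temperature when $d\ge3$. The second question has been answered in mean-field geometries. Schramm \cite{Schramm} treated the complete graph; Adamczak, Kotowski and Mi\l o\'s \cite{AKM} the Hamming graph; and Hammond \cite{Hammond} and Betz, Ehlert, Lees and Roth \cite{BELR} regular trees. Elboim and Sly list the existence of a critical time on the lattice as an open problem, pointing out that infinite cycles might appear and later disappear. Comparison with percolation cannot decide it: on graphs of bounded degree, infinite cycles appear strictly later than infinite clusters \cite{Muhl}.

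In this paper we settle the second question on $\Z^d$ for a class of long range rates. Let $J:\Z^d\to[0,\infty)$ be symmetric, with $J(0)=0$ and $\sum_xJ(x)=1$, and let each pair $\{x,y\}$ swap at rate $J(x-y)$. The pairs which have swapped by time $\beta$ form a Long Range Percolation (LRP) graph with connection probabilities $1-e^{-\beta J(x-y)}$. This lets us use an idea from the work of Crawford and Sly \cite{CS} on the heat kernel of LRP clusters. They reveal edges in stages of increasing length and contract the pieces already built. The next batch of edges is independent of those pieces, and joins them much as an Erd\H{o}s--R\'enyi graph or a branching process would. We run this construction through infinitely many stages, with cycles in place of clusters.

\subsection{Statement of Main Result}

Let $\pi_\beta$ be the permutation at time $\beta$, and let $N\in\mathbb N\cup\{\infty\}$ be the length of its cycle through the origin. Put
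\[
m(\beta)=\bP(N=\infty),\qquad \chi(\beta)=\E N .
\]
We write $|x|$ for the $\ell^\infty$ norm. Our hypothesis is that $J$ is spread out and has a heavy tail:
\begin{equation}\label{Eq:Cond}
J(x)\le A\,(R\vee|x|)^{-d}\ \text{ for all }x,\qquad
\sum_{|x|>L}J(x)\ge A^{-1}L^{-\alpha}\ \text{ for all }L\ge R .
\end{equation}

\begin{maintheorem}\label{T:sharp}
Let $d\ge1$, $0<\alpha<d/12$ and $A\ge1$. There is $R_0=R_0(d,\alpha,A)$ such that, if $J$ satisfies \eqref{Eq:Cond} with $R\ge R_0$, then there exists $\beta_c\in(1/2,2)$ with the following properties.
\begin{enumerate}
\item For each $\beta\le\beta_c$, almost surely all cycles of $\pi_\beta$ are finite.
\item For each $\beta>\beta_c$, almost surely $\pi_\beta$ has an infinite cycle.
\end{enumerate}
\end{maintheorem}

Two families of rates satisfy the hypothesis. The first is $J(x)\propto(R+\|x\|_2)^{-s}$ for $x\ne0$, with $d<s<13d/12$ and $R$ large. Here \eqref{Eq:Cond} holds with $\alpha=s-d$ and $A=A(d,s)$. When $d\ge25$ this family includes rates of finite variance. The second is $J(x)=Z_s^{-1}\|x\|_2^{-s}$ with $s$ close enough to $d$. Since $Z_s\asymp(s-d)^{-1}$, we may take $\alpha=d/13$, $A=A(d)$ and $R=Z_s^{1/d}$, which tends to infinity as $s\downarrow d$.

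The proof also describes the transition, which is continuous.

\begin{maintheorem}\label{T:exp}
Under the hypotheses of Theorem \ref{T:sharp} there are $A_1,A_2\in(0,\infty)$ such that
\begin{align*}
\chi(\beta)&\sim A_1(\beta_c-\beta)^{-1} &&\text{as }\beta\uparrow\beta_c,\\
\bP(N>n)&\sim A_2\,n^{-1/2} &&\text{as }n\to\infty,\text{ at }\beta=\beta_c,\\
\tfrac17(\beta-\beta_c)\le m(\beta)&\le20(\beta-\beta_c) &&\text{for }\beta_c\le\beta\le2 .
\end{align*}
\end{maintheorem}

As far as we know, neither a critical time nor a critical exponent was previously established for an interchange process on $\Z^d$. For LRP itself, these exponents have been obtained by the lace expansion \cite{HHS} and by the renormalization method of Hutchcroft \cite{Hutch}. Both arguments rely on correlation inequalities which are not available for cycles.

We do not treat nearest neighbor rates, for which the question of \cite{ES} remains open. The constant $1/12$ is what our estimates give. By analogy with percolation, we expect Theorem \ref{T:exp} to hold for spread out power laws whenever $s-d<d/3$.

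\subsection{Proof Outline}

At level $k$ we keep only the swaps of length at most $L_k$. Let $u_k$ be the part of the total rate that is still missing. The swaps added in the next stage are so diffuse that they should join the existing cycles like a branching process. For the generating function $M(h)=\E[1-e^{-hN}]$ this means that $M$ nearly solves Burgers' equation. At $h=0$ it means that
\[
\Phi_k(\beta)=\frac1{\text{mean cycle length at level }k}-\beta u_k
\]
is nearly independent of $k$. At level $0$ there are no swaps, and $\Phi_0(\beta)=1-\beta$. If the increments $\Phi_{k+1}-\Phi_k$ are summable in $C^1$, with small sum, then the limit is strictly decreasing. Its zero is the critical time.

There are two obstacles. First, Burgers' equation says nothing about very rare, very long cycles. The probability left uncontrolled at one level is inherited by all later levels, and would eventually dominate. Without a BK inequality it has to be removed by hand. We treat long cycles as local defects. Following \cite{CS}, we dominate the remaining contracted cycles by a subcritical branching process. This shows that a defect grows more slowly than our threshold for a long cycle, so that it is eventually absorbed.

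Second, we know nothing about the sign of the $\beta$-derivative contributed by short swaps. We never compute it. The increment $\Phi_{k+1}-\Phi_k$ is very small and its high derivatives obey crude bounds, so its first derivative is small by interpolation.

Several ingredients besides \cite{CS} are borrowed. The bound on the rate of splitting is Schramm's \cite{Schramm}. Differential inequalities for $M$ go back to Aizenman and Barsky \cite{AB}. Following the susceptibility as a cutoff on edge lengths is lifted is the approach of \cite{Hutch}. Locating a critical point by nested intervals is the method of Bleher and Sinai \cite{BS}.

Section \ref{S:loops} sets up the stages and controls the long cycles. Section \ref{S:abstract} derives the approximate Burgers equation for general rates. Section \ref{S:proof} combines the two.

\section{Loop Structure}\label{S:loops}

A \emph{kernel} is a symmetric summable function $Q:\Z^d\to[0,\infty)$ with $Q(0)=0$. Let $\T=\mathbb R/\Z$. A \emph{link} is a pair $\ell=(\{x,y\},t)$ with $t\in\T$, and its \emph{endpoints} are $(x,t)$ and $(y,t)$. Under $\bP_Q$, the configuration $\omega$ is a Poisson process of links whose intensity $\nu_Q$ is $Q(x-y)\,dt$ on the pair $\{x,y\}$.

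The \emph{trajectory} from a point of $\Z^d\times\T$ moves along its circle at unit speed and crosses each link it meets. During one lap it is a random walk with jump rate $\|Q\|_1$, so it is well defined both forwards and backwards. The trajectories partition $\Z^d\times\T$ into \emph{loops}. The \emph{length} of a loop is its number of laps, possibly infinite. This is also its Lebesgue measure, and its number of points at any fixed time. Let $N(x,t)$ be the length of the loop through $(x,t)$. Its law does not depend on $(x,t)$. For $Q=\beta J$, the variable $N=N(0,0)$ is the cycle length of the introduction.

Suppose we add a link. If its endpoints lie on different loops, these merge, except that two infinite loops are rewired into two infinite loops. If its endpoints lie on the same loop, that loop is cut into the two arcs between them. For an infinite loop, one arc is finite and the other infinite.

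A link \emph{touches} a set containing one of its endpoints. The following facts are immediate for integers $n\ge1$.
\begin{enumerate}
\item[(L1)] The trajectory of duration $n$ from $(x,t)$ determines whether $N(x,t)\le n$. It is unchanged by adding links which do not touch it.
\item[(L2)] The links touching it have $\nu_K$-measure at most $n\|K\|_1$, for any kernel $K$.
\item[(L3)] Given $t$ and a link $\ell$, there are at most $2n$ vertices $x$ such that $\ell$ touches the trajectory of duration $n$ from $(x,t)$.
\end{enumerate}
Such a trajectory crosses finitely many links. Hence it stabilizes almost surely along any sequence of configurations increasing to $\omega$.

Write $D_\ell F(\omega)=F(\omega\cup\{\ell\})-F(\omega)$. We use three published results on a Poisson process with intensity $\nu$.
\begin{enumerate}
\item[(P1)] \cite[Chapter 19]{LP}. Let $F$ be bounded and let $\nu'$ be finite. The $r$-th derivative in $\tau$ of $\E F$ under the intensity $\nu+\tau\nu'$ is $\int\E[D_{\ell_1}\cdots D_{\ell_r}F]\,\nu'(d\ell_1)\cdots\nu'(d\ell_r)$.
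\item[(P2)] \cite[Chapter 20]{LP}. Let $\omega^v$ be obtained by keeping each link of $\omega$ with probability $v$ and adding an independent Poisson process of intensity $(1-v)\nu$. If $F,G\in L^2(\bP)$ and $DF,DG\in L^2(\bP\otimes\nu)$, then
\[
\Cov(F,G)=\int_0^1\!\!\int\E\big[D_\ell F(\omega)\,D_\ell G(\omega^v)\big]\,\nu(d\ell)\,dv .
\]
\item[(P3)] \cite[Proposition 3.1]{Wu}. If $G$ is integrable, $|D_\ell G|\le b$ and $\int|D_\ell G|^2\nu(d\ell)\le V$ almost surely, then $\bP(G-\E G>w)\le\exp(-w^2/(2V+2bw))$ for $w>0$.
\end{enumerate}

We now choose the scales. Fix $\sigma\in(\alpha/d,1/12)$, and then $\eta>0$ so that
\[
6(2\sigma+\eta)(1+\eta)+5\eta<1 .
\]
Constants $c,C$ depend only on $d,\alpha,A,\sigma,\eta$, and $R$ is always taken large in terms of these. Let
\[
\lambda_0=R^d/A,\qquad\lambda_{k+1}=\lambda_k^{1+\eta},\qquad L_k=(A\lambda_k)^{1/d}.
\]
For any fixed $c>0$ and large $R$ we have $\sum_{j\ge k}\lambda_j^{-c}\le2\lambda_k^{-c}$. Put $J_0=0$, and $J_k(x)=J(x)\one_{\{|x|\le L_k\}}$ for $k\ge1$. Set
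\[
K_k=J_{k+1}-J_k,\qquad u_k=1-\|J_k\|_1,\qquad a_k=\beta(u_k-u_{k+1}),\qquad n_k=\lceil u_k^{-2}\lambda_k^{\eta}\rceil .
\]
By \eqref{Eq:Cond} and the choice of $\eta$,
\begin{equation}\label{Eq:Scales}
\|K_k\|_\infty\le\lambda_k^{-1},\qquad u_k\ge\lambda_k^{-\sigma},\qquad\lambda_{k+1}^\sigma\le\lambda_k^{1/12},\qquad n_k^6\le n_{k+1}^6\le64\,\lambda_k^{1-5\eta}.
\end{equation}
Write $\bP_k$ and $\E_k$ for the law and expectation with kernel $\beta J_k$. Define
\[
\chi_k(\beta)=\E_k[N\wedge n_k],\qquad\Phi_k(\beta)=\frac1{\chi_k(\beta)}-\beta u_k,\qquad\delta_k=\tfrac14\lambda_{k+1}^{-\sigma},
\]
and
\[
I_0=[1/2,2],\qquad I_{k+1}=\{\beta\in I_k:\Phi_k(\beta)\ge-\delta_k\}.
\]
At this point we do not know that the $I_k$ are intervals.

\begin{theorem}\label{T:tail}
For all $k\ge0$, $\beta\in I_{k+1}$ and $\tau\in[0,1]$,
\[
\bP_{\beta(J_k+\tau K_k)}(N>n_{k+1})\le\lambda_{k+1}^{-3}.
\]
In particular $\bP_k(N>n_k)\le\lambda_k^{-3}$ for all $k\ge0$ and $\beta\in I_k$.
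\end{theorem}

We prove a stronger statement which can be iterated. Let $W_k=\lceil\lambda_k^{3/\eta}\rceil$, so that $W_{k+1}/W_k$ is within a factor $2$ of $\lambda_k^3$. A \emph{$k$-box} is a cube of side $W_k$ in $\Z^d$. A loop is \emph{$k$-good} if its length is at most $n_k$ and its projection to $\Z^d$ has diameter at most $W_k$. Otherwise it is \emph{$k$-bad}. Let $Y_k(B)$ be the measure of the set of points of $B\times\T$ which lie on $k$-bad loops. Fix an integer $p\ge(6d+4)/\eta^2$. The induction hypothesis, for $\beta\in I_k$ and a $k$-box $B$, is
\begin{equation}\label{Eq:Ind}
\E_k\big[(1+Y_k(B)/n_k)^p;\ Y_k(B)>0\big]\le\lambda_k^{-3d-3}.
\end{equation}
It holds for $k=0$, where there are no links.

For the rest of this section fix $k$, $\beta\in I_{k+1}$ and $\tau\in[0,1]$. Let $\omega$ have law $\bP_k$. Let $\omega'$ be obtained from $\omega$ by adding an independent Poisson process of \emph{new} links with kernel $\tau\beta K_k$. In Steps 1 and 2, loops and their lengths are those of $\omega$, and good means $k$-good.

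\subsection{Step 1: Concentration of the Offspring Mean}

Put $\rho=u_{k+1}/(2u_k)$, so that $\frac12\lambda_k^{-1/12}\le\rho\le\frac12$. Since $\Phi_k\ge-\delta_k\ge-\beta u_{k+1}/2$,
\begin{equation}\label{Eq:Gap}
1-a_k\chi_k=\frac{\Phi_k+\beta u_{k+1}}{\Phi_k+\beta u_k}\ge\rho .
\end{equation}
The definition of $n_k$ gives
\begin{equation}\label{Eq:Growth}
n_{k+1}\ge\frac{\lambda_k^{\eta^2}}{8\rho^2}\,n_k .
\end{equation}
Define
\[
G(x,t)=\beta\sum_yK_k(y-x)\,N(y,t)\one_{\{N(y,t)\le n_k\}},
\]
and call the point $(x,t)$ \emph{heavy} if $G(x,t)>1-\rho/2$.

\begin{lemma}\label{L:heavy}
Each point is heavy with probability at most $\exp(-c\lambda_k^{1/6})$.
\end{lemma}

\begin{proof}
By \eqref{Eq:Gap}, $\E G\le a_k\chi_k\le1-\rho$. By (L1), (L3) and $\beta\le2$, we have $|D_\ell G|\le4n_k^2/\lambda_k$. By (L1) and (L2), $\int|D_\ell G|\,\nu_{\beta J_k}(d\ell)\le4n_k^2$. So (P3) applies with $V=16n_k^4/\lambda_k$ and $w=\rho/2$, and gives the bound $\exp(-c\rho^2\lambda_k/n_k^4)$. Now use \eqref{Eq:Scales}.
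\end{proof}

\subsection{Step 2: Gluing the Good Loops}

A new link is \emph{light} if neither endpoint is heavy. Contract each good loop to a point, and join two such points when a light link connects the loops. We call the resulting components \emph{clusters}. The \emph{size} of a cluster is the total length of its loops.

Let $S\subset\Z^d\times\T$ be determined by $\omega$. Assume that $S$ is either a good loop, or a subset of the union of the bad loops with finite measure $|S|$. Let $T(S)$ be the total length of the good loops outside $S$ which can be reached from $S$ through light links and good loops.

\begin{lemma}\label{L:branch}
For every $w>0$,
\[
\bP\big(T(S)>4|S|/\rho+w\ \big|\ \omega\big)\le\exp\Big(-\frac{\rho^2w}{16\,n_k}\Big).
\]
\end{lemma}

\begin{proof}
Reveal the new links touching $S$, and then those touching each newly reached loop in turn. Given $\omega$, this exploration is dominated by the following branching process. An individual is $S$ or a good loop. For each non-heavy point $(x,t)$ of the individual and each $y$ with $(y,t)$ on a good loop, that loop is born as a child with intensity $\beta K_k(y-x)\,dt$.

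Let $\kappa=\rho/(4n_k)$ and $\vartheta=\kappa\rho/4$. We have $e^v-1\le v(1+v)$ on $[0,1]$. Hence, at a non-heavy point,
\[
\beta\sum_yK_k(y-x)\big(e^{\kappa N(y,t)}-1\big)\one_{\{N(y,t)\le n_k\}}\le\kappa(1+\rho/4)(1-\rho/2)\le\kappa-\vartheta .
\]
Let $T_g(S)$ be the total length in generations $1,\dots,g$. By the exponential formula for Poisson processes and induction on $g$,
\[
\E[e^{\vartheta T_g(S)}\mid\omega]\le e^{(\kappa-\vartheta)|S|}
\]
for every possible ancestor $S$. Indeed, a child $\gamma$ contributes $e^{\vartheta|\gamma|}\,\E[e^{\vartheta T_{g-1}(\gamma)}\mid\omega]\le e^{\kappa|\gamma|}$. Let $g\to\infty$ and apply Markov's inequality, noting that $\kappa/\vartheta=4/\rho$.
\end{proof}

\subsection{Step 3: Assembling the Estimates}

\begin{proof}[Proof of Theorem \ref{T:tail}]
Assume \eqref{Eq:Ind} at level $k$, and write $n=n_{k+1}$. Let $B$ be a $(k+1)$-box. Let $B'$ and $B''$ be its neighborhoods of radius $W_{k+1}$ and $2W_{k+1}$. Let $Y$ be the variable $Y_{k+1}(B)$ computed in $\omega'$. We will show that
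\begin{equation}\label{Eq:Goal}
\E\big[(1+Y/n)^p;\ Y>0\big]\le\lambda_{k+1}^{-3d-3}.
\end{equation}
For $\tau=1$ this closes the induction. It also gives the theorem, because if $0\in B$ and $N>n$ in $\omega'$, then $Y>0$.

Let $S$ be the set of points of $B''\times\T$ lying on $k$-bad loops of $\omega$. Let $E$ be the event that all of the following hold.
\begin{enumerate}
\item[(a)] No new link has a heavy endpoint in $B''\times\T$.
\item[(b)] Every cluster meeting $B'\times\T$ has size at most $n/2$.
\item[(c)] $T(S)\le4|S|/\rho+n/2$.
\item[(d)] In $\omega'$, no lap from time $0$ to time $1$ which visits $B'$ makes more than $n$ jumps.
\end{enumerate}

By Lemma \ref{L:heavy}, the expected number of links violating (a) is at most $2|B''|\exp(-c\lambda_k^{1/6})$. A good loop meeting $B'\times\T$ contains a point $(x,0)$ with $x\in B''$, and $5n_k/\rho\le n/4$ by \eqref{Eq:Growth}. So Lemma \ref{L:branch} with $w=n/4$, together with \eqref{Eq:Growth}, shows that (b) or (c) fails with probability at most $(|B''|+1)\exp(-c\lambda_k^{\eta^2})$. By translation invariance, the expected number of laps violating (d) is at most $|B'|\,\E[1+\Pi;\,\Pi>n]$, where $\Pi$ is Poisson with mean $2$. Therefore
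\begin{equation}\label{Eq:Fresh}
\bP(E^c)\le CW_{k+1}^d\exp(-c\lambda_k^{\eta^2}).
\end{equation}

Let $U$ be the union of $S$ and the good loops counted in $T(S)$. On $E$ we have $|U|\le5|S|/\rho+n/2$. We claim that, on $E$,
\begin{equation}\label{Eq:Claim}
Y\le|U|,\qquad\text{and}\qquad Y=0\ \text{ if }\ |U|\le n .
\end{equation}

Take a point of $B'\times\T$ outside $U$. It lies on a good loop of $\omega$, and we let $\mathcal C$ be the cluster of that loop. By (b), $\mathcal C$ and the new links touching it occupy a set of diameter at most $n(W_k+L_{k+1})\le W_{k+1}$, which therefore lies over $B''$. By (a), all these links are light. None of them leads to a bad loop, since its endpoint would be in $S$ and we would have $\mathcal C\subset U$. Thus every new link touching $\mathcal C$ has both endpoints in $\mathcal C$. The $\omega'$-loop of our point is then contained in $\mathcal C$, and so it is $(k+1)$-good.

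We conclude that the $(k+1)$-bad loops of $\omega'$ meet $B'\times\T$ only inside $U$. This gives $Y\le|U|$.

Now suppose that $|U|\le n$ and that a $(k+1)$-bad loop of $\omega'$ meets $B\times\T$. Follow it from there for time $n+1$. By (d), it moves a distance at most $n(n+2)L_{k+1}\le W_{k+1}/2$. So it stays over $B'$, and hence inside $U$. As $|U|\le n$, the loop has length at most $n$. It then also has diameter at most $W_{k+1}$, so it is $(k+1)$-good. This contradiction proves \eqref{Eq:Claim}.

Put $X=5|S|/(\rho n)$. On $E\cap\{Y>0\}$, \eqref{Eq:Claim} gives $X>1/2$ and $1+Y/n\le3/2+X\le4X$. By \eqref{Eq:Growth}, $X\le C\lambda_k^{-\eta^2}|S|/n_k$. Hence
\begin{equation}\label{Eq:Rec}
\E\big[(1+Y/n)^p;\ Y>0\big]\le C\lambda_k^{-\eta^2p}\,\E(|S|/n_k)^p+(1+W_{k+1}^d)^p\,\bP(E^c).
\end{equation}

It remains to bound the moment of $|S|$. Cover $B''$ by at most $C\lambda_k^{3d}$ $k$-boxes $B_i$ from a tiling, so that $|S|\le\sum_iY_k(B_i)$. The variable $Y_k(B_i)$ is determined by the links of $\omega$ with an endpoint within distance $W_k$ of $B_i$. These links have length at most $L_k\le W_k$. So the boxes split into $5^d$ families, within each of which the $Y_k(B_i)$ are independent.

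By \eqref{Eq:Ind}, $\E(Y_k(B_i)/n_k)^j\le\lambda_k^{-3d-3}$ for $1\le j\le p$. Expand the $p$-th power of the sum over one family. The terms involving exactly $j$ distinct boxes contribute at most $C(C\lambda_k^{-3})^j$. Thus $\E(|S|/n_k)^p\le C\lambda_k^{-3}$.

The first term on the right of \eqref{Eq:Rec} is therefore at most $C\lambda_k^{-6d-7}$. By \eqref{Eq:Fresh}, the second decays faster than any power of $\lambda_k$. Since $\lambda_{k+1}\le\lambda_k^2$, \eqref{Eq:Goal} follows for large $R$.
\end{proof}

\section{An Abstract Coagulation Estimate}\label{S:abstract}

The estimates of this section hold for arbitrary kernels, and make no use of \eqref{Eq:Cond}. Given kernels $Q$ and $K$, put $a=\|K\|_1$ and
\[
M(\tau,h)=\E_{Q+\tau K}\big[1-e^{-hN}\big],\qquad0\le\tau\le1,\quad h>0 .
\]

\begin{lemma}\label{L:Burgers}
The function $M$ is continuously differentiable, and
\begin{equation}\label{Eq:Burgers}
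\big|\partial_\tau M-aM\,\partial_hM\big|\le16\,\|K\|_\infty\big(1+\|Q+K\|_1\big)\,\E_{Q+\tau K}\Big[\big(N\wedge(1+h^{-1})\big)^3\Big].
\end{equation}
\end{lemma}

\begin{proof}
Write $\E=\E_{Q+\tau K}$, $N_y=N(y,0)$ and $\bar\jmath=j\wedge(1+h^{-1})$. Let $\psi(j)=je^{-hj}$, and let both $\psi(j)$ and $j\psi(j)$ be $0$ at $j=\infty$. Then $\partial_hM=\E\psi(N)$, and
\begin{equation}\label{Eq:psi}
\psi(j)\le\bar\jmath,\qquad j\psi(j)\le\bar\jmath^{\,2},\qquad\sum_{i<j}\psi(i)\le\bar\jmath^{\,2}.
\end{equation}

Both $e^{-hN}$ and $\psi(N)$ have the form $\sum_nw_n\one_{\{N\le n\}}$ with $\sum_nn|w_n|<\infty$. By (L1) and (L2), they satisfy the hypotheses of (P2). For the same reason, (P1) with $r=1$ holds for $F=e^{-hN}$ and the infinite measure $\nu'=\nu_K$. To see this, restrict the added links to a finite box and let the box grow. Trajectories stabilize and $\int|D_\ell F|\,d\nu_K$ is uniformly bounded, so dominated convergence applies. The same argument shows that the derivative is continuous.

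Translating the added link so that it has an endpoint over the origin, we get
\[
\partial_\tau M=-\frac12\sum_yK(y)\int_0^1\E\Big[\sum_zD_{(\{0,y\},t)}e^{-hN_z}\Big]dt .
\]
The inner sum is the change in the total of $\psi(|\gamma|)$ over loops $\gamma$. Its law does not depend on $t$, so we take $t=0$. Let
\[
\Delta(i,j)=\psi(i)+\psi(j)-\psi(i+j)=\psi(i)(1-e^{-hj})+\psi(j)(1-e^{-hi}).
\]
The change is $-\Delta(N_0,N_y)$ if $(0,0)$ and $(y,0)$ lie on different loops. It is $\Delta(i,j)$ if they cut one loop into arcs of lengths $i$ and $j$. Both formulas remain correct for infinite loops. Hence
\[
\partial_\tau M=\frac12\sum_yK(y)\,\E\Delta(N_0,N_y)-\frac12\sum_yK(y)\,\E\big[\Delta(N,N)+\Delta(i,j);\ \text{same loop}\big].
\]

As $(y,0)$ runs over the loop of the origin, each integer in $[1,N)$ occurs twice as an arc length. Since $0\le\Delta(i,j)\le\psi(i)+\psi(j)$, \eqref{Eq:psi} bounds the last term in absolute value by $2\|K\|_\infty\E\bar N^2$. By symmetry, the first term equals
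\[
\sum_yK(y)\,\E\big[\psi(N_0)(1-e^{-hN_y})\big]=aM\,\partial_hM-\sum_yK(y)\Cov\big(\psi(N_0),e^{-hN_y}\big).
\]

To bound the covariances, let $N'$ and $N''$ be the lengths of the loops through the endpoints of a link $\ell$. Adding $\ell$ replaces at most two loops by at most two others. So \eqref{Eq:psi} gives
\[
\Sigma_\ell:=\sum_z|D_\ell\psi(N_z)|\le2(\bar N'+\bar N'')^2,\qquad
\Sigma'_\ell:=\sum_z|D_\ell e^{-hN_z}|\le2(\bar N'+\bar N'').
\]
Apply (P2), sum over $y$, and again translate $\ell$ to the origin. H\"older's inequality then gives
\[
\sum_y\big|\Cov(\psi(N_0),e^{-hN_y})\big|\le\frac{\|Q+K\|_1}2\,\sup_\ell\|\Sigma_\ell\|_{3/2}\,\|\Sigma_\ell'\|_3\le16\,\|Q+K\|_1\,\E\bar N^3 .
\]
Since $\bar N\ge1$, this proves \eqref{Eq:Burgers}.
\end{proof}

\begin{corollary}\label{C:char}
Let $h>0$ and $z\ge0$. Suppose that the right side of \eqref{Eq:Burgers}, evaluated at $h$, is at most $\varepsilon$ for all $\tau\in[0,1]$. Then there are $\Gamma\ge1$ and $\varepsilon'\in[-\varepsilon,\varepsilon]$ with
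\[
M(1,h)-z=\Gamma\big(M(0,h+az)-z+\varepsilon'\big).
\]
\end{corollary}

\begin{proof}
Let $f(\tau)=M(\tau,h+az(1-\tau))-z$. The right side of \eqref{Eq:Burgers} is nonincreasing in $h$, so $|f'-(a\,\partial_hM)f|\le\varepsilon$. Since $a\,\partial_hM\ge0$, an integrating factor gives the claim.
\end{proof}

We also need a crude bound on the dependence on $\beta$.

\begin{lemma}\label{L:smooth}
If $\|K\|_1\le1$ and $n\in\mathbb N$, then $\beta\mapsto\E_{\beta K}[N\wedge n]$ is smooth, and its $r$-th derivative is at most $C_rn^{r+1}$ in absolute value. Here $C_r$ depends only on $r$.
\end{lemma}

\begin{proof}
First restrict all links to a finite box, and apply (P1) to $F=N\wedge n$. Given $\ell_1,\dots,\ell_r$, select links from this list one at a time. A link may be selected if it touches the trajectory of duration $n$ from the origin in the configuration formed by $\omega$ and some subset of the links already selected. If a link can never be selected, then by (L1) it never affects $F$, and $D_{\ell_1}\cdots D_{\ell_r}F=0$. By (L2), the tuples in which every link is selected have $\nu_K^{\otimes r}$-measure at most $r!\,(2^rn)^r$. On these, $|D_{\ell_1}\cdots D_{\ell_r}F|\le2^rn$.

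These bounds hold for all $r$, uniformly in the box, and the expectations converge as the box grows. So the limit is smooth and obeys the same bounds.
\end{proof}

Finally, we recall the Landau--Kolmogorov inequality. Let $f$ be $C^r$ on an interval of length at least $1/4$, and let $\|\cdot\|$ denote the supremum norm there. Then, for $1\le j<r$ and $0<t\le1$,
\begin{equation}\label{Eq:LK}
\|f^{(j)}\|\le C_r\big(t^{-j}\|f\|+t^{r-j}\|f^{(r)}\|\big).
\end{equation}
It follows by comparing $f$ with its Taylor polynomial on subintervals of length $t/4$.

\section{Proof of Theorems \ref{T:sharp} and \ref{T:exp}}\label{S:proof}

Fix an integer $r\ge2+1/\eta$. Define
\[
M_k(h)=\E_k[1-e^{-hN}],\qquad\widetilde M_k(h)=\E_k[1-e^{-h(N\wedge n_k)}],\qquad M(h)=\E_{\beta J}[1-e^{-hN}].
\]
Since trajectories stabilize, $M_k\to M$ pointwise on $(0,\infty)$. The convergence is locally uniform, because these functions are monotone and continuous. Also $M(0+)=m(\beta)$.

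\subsection{Estimates on the Recursion}

Let $\beta\in I_k$. With probability at least $e^{-2}$ there is no link at the origin, and then $N=1$. Together with Theorem \ref{T:tail}, this gives
\begin{equation}\label{Eq:Basic}
0\le M_k-\widetilde M_k\le\lambda_k^{-3},\qquad\widetilde M_k'\ge e^{-4}\ \text{ on }[0,2].
\end{equation}
The function $\widetilde M_k$ is concave, and $\widetilde M_k(h)\ge1-e^{-h}$. So it has a convex inverse $H_k:[0,1/2]\to[0,\log2]$.

The derivative $H_k^{(r)}$ is a linear combination of terms $(\widetilde M_k')^{-r}\prod_i(\widetilde M_k^{(j_i)}/\widetilde M_k')$ with $\sum_i(j_i-1)=r-1$. Since $|\widetilde M_k^{(j)}|\le n_k^{j-1}\widetilde M_k'$, we obtain
\begin{equation}\label{Eq:Hr}
\|H_k^{(r)}\|\le Cn_k^{r-1}.
\end{equation}
Put $\Psi_k(z)=H_k(z)-\beta u_kz$ for $z\in[0,1/2]$. Then
\[
\Psi_k(0)=0,\qquad\Psi_k'(0)=\Phi_k(\beta),\qquad\Psi_0''(z)=(1-z)^{-2}.
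\]

\begin{lemma}\label{L:step}
If $\beta\in I_{k+1}$, then
\[
|\Phi_{k+1}(\beta)-\Phi_k(\beta)|\le Cn_{k+1}^4\lambda_k^{\eta-1}\le\lambda_k^{-1/3},\qquad\|\Psi_{k+1}''-\Psi_k''\|\le\lambda_k^{-\eta}.
\]
\end{lemma}

\begin{proof}
Write $n=n_{k+1}$ and $\lambda=\lambda_k$. We use Corollary \ref{C:char} with $Q=\beta J_k$ and $K=\beta K_k$. For $h\ge1/\lambda$, Theorem \ref{T:tail} bounds the expectation in \eqref{Eq:Burgers} by $n^3+8$. So the corollary applies to all such $h$ with $\varepsilon=Cn^3/\lambda$. We may assume $\varepsilon\ge1/\lambda$.

Fix $z\in[0,1/2]$, and let $h_*=H_k(z)-a_kz$. By convexity, $h_*\ge(\Phi_k+\beta u_{k+1})z\ge0$. Let $t=3e^4\varepsilon$, which is less than $1$.

By \eqref{Eq:Basic}, $M_k(H_k(z)+t)\ge z+3\varepsilon$. The corollary at $h=h_*+t$ gives $M_{k+1}(h_*+t)\ge z+2\varepsilon$. Hence $\widetilde M_{k+1}(h_*+t)\ge z$, that is, $H_{k+1}(z)\le h_*+t$.

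If $h_*\ge2t$, then likewise $M_k(H_k(z)-t)\le z-2\varepsilon$. The corollary at $h=h_*-t$ then gives $H_{k+1}(z)\ge h_*-t$. If $h_*<2t$, then trivially $H_{k+1}(z)\ge h_*-2t$.

The function $f=\Psi_{k+1}-\Psi_k$ equals $H_{k+1}(z)-h_*$, so $\|f\|\le Cn^3/\lambda$. By \eqref{Eq:Hr}, $\|f^{(r)}\|\le Cn^r$. Now \eqref{Eq:LK}, with step $n^{-1}\lambda^{-\eta}$, gives
\[
\|f^{(j)}\|\le Cn^{3+j}\lambda^{j\eta-1},\qquad j=1,2 .
\]
Since $f'(0)=\Phi_{k+1}-\Phi_k$, the lemma follows from the last inequality in \eqref{Eq:Scales}.
\end{proof}

Summing over the levels, we have for $\beta\in I_k$ and $z\in[0,1/2]$
\begin{equation}\label{Eq:State}
\tfrac12\le\Psi_k''(z)\le5,\qquad\Phi_kz+\tfrac14z^2\le\Psi_k(z)\le\Phi_kz+\tfrac52z^2 .
\end{equation}

\subsection{The Critical Time}

\begin{lemma}\label{L:nested}
For every $k$, the set $I_k$ is an interval $[1/2,b_k]$, and $\Phi_k(b_{k+1})=-\delta_k$. Moreover $|\Phi_{k+1}'-\Phi_k'|\le\lambda_k^{-\eta}$ on $I_{k+1}$.
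\end{lemma}

\begin{proof}
We show by induction that $I_k=[1/2,b_k]$, that $\Phi_k(b_k)<-\delta_k$, and that on $I_k$
\begin{equation}\label{Eq:Mono}
|\Phi_k(\beta)-(1-\beta)|\le\sum_{j<k}\lambda_j^{-1/3},\qquad|\Phi_k'(\beta)+1|\le\sum_{j<k}\lambda_j^{-\eta}.
\end{equation}
This holds for $k=0$ with $b_0=2$, since $\Phi_0(\beta)=1-\beta$.

Assume it for $k$. Then $\Phi_k$ is strictly decreasing on $I_k$ and $\Phi_k(1/2)>0$. So $I_{k+1}=[1/2,b_{k+1}]$, where $\Phi_k(b_{k+1})=-\delta_k$. By \eqref{Eq:Mono}, $b_{k+1}\ge3/4$.

Let $g=\Phi_{k+1}-\Phi_k$ on $I_{k+1}$, and let $n=n_{k+1}$. Lemma \ref{L:step} gives $\|g\|\le Cn^4\lambda_k^{\eta-1}$. Lemma \ref{L:smooth} and the bounds $\chi_k,\chi_{k+1}\ge1$ give $\|g^{(r)}\|\le Cn^{2r}$. By \eqref{Eq:LK}, with step $n^{-2}\lambda_k^{-\eta}$, and by \eqref{Eq:Scales},
\[
\|g'\|\le Cn^6\lambda_k^{2\eta-1}\le\lambda_k^{-\eta}.
\]
This proves \eqref{Eq:Mono} at level $k+1$. Finally, $\delta_k\ge\frac14\lambda_k^{-1/12}$ and $\delta_{k+1}\le\delta_k/2$. Hence
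\[
\Phi_{k+1}(b_{k+1})\le-\delta_k+\lambda_k^{-1/3}<-\delta_{k+1}. \qedhere
\]
\end{proof}

Define $\beta_c=\lim_kb_k$, so that $\bigcap_kI_k=[1/2,\beta_c]$. On this interval $\Phi_k$ converges in $C^1$ to a function $\Phi$ with $|\Phi'+1|\le1/10$. We have
\[
|\Phi_k(\beta_c)+\delta_k|\le2(b_{k+1}-\beta_c)\to0,
\]
so $\Phi(\beta_c)=0$. By \eqref{Eq:Mono}, $|\beta_c-1|\le2\lambda_0^{-1/3}$. By Lemma \ref{L:step},
\begin{equation}\label{Eq:Crit}
|\Phi_k(\beta_c)|\le2\lambda_k^{-1/3}\le\delta_k/100 .
\end{equation}

\subsection{At and Below the Critical Time}

If $\beta<1/2$, the cycle of the origin is contained in its LRP cluster. That cluster is dominated by a subcritical branching process, so $m(\beta)=0$.

Let $\beta\in[1/2,\beta_c]$. By Lemma \ref{L:step}, $\Psi_k$ converges in $C^2[0,1/2]$ to a function $\Psi$. It satisfies
\[
\Psi(0)=0,\qquad\Psi'(0)=\Phi(\beta)\ge0,\qquad\tfrac12\le\Psi''\le5 .
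\]
In particular $\Psi(z)>0$ for $z>0$. As $u_k\to0$, we have $H_k\to\Psi$. Passing to the limit in $\widetilde M_k(H_k(z))=z$ with the help of \eqref{Eq:Basic}, we obtain
\begin{equation}\label{Eq:Inverse}
M(\Psi(z))=z,\qquad0<z\le1/2 .
\end{equation}
Letting $z\downarrow0$ gives $m(\beta)=0$. By translation invariance, part (1) of Theorem \ref{T:sharp} follows.

For $\beta\in[1/2,\beta_c)$, \eqref{Eq:Inverse} also gives
\[
\chi(\beta)=\lim_{h\downarrow0}\frac{M(h)}h=\frac1{\Phi(\beta)}.
\]
This is the first claim of Theorem \ref{T:exp}, with $A_1=1/|\Phi'(\beta_c)|$.

At $\beta=\beta_c$ we have $\Psi'(0)=0$. Then \eqref{Eq:Inverse} gives $M(h)\sim(2h/\Psi''(0))^{1/2}$ as $h\downarrow0$. Since $M(h)=h\int_0^\infty e^{-hx}\,\bP(N>x)\,dx$, the Tauberian theorem for monotone densities \cite[XIII.5]{Feller} gives the second claim, with $A_2=(2/(\pi\Psi''(0)))^{1/2}$.

\subsection{Above the Critical Time}

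Once $\beta$ has left the intervals $I_k$, Theorem \ref{T:tail} is no longer available. We do not need it, because we can now keep $h$ away from $0$ at every stage.

\begin{lemma}\label{L:prop}
There is a constant $C_1$ with the following property. Let $\beta\ge1/2$, $k\ge0$ and $z\in(0,1)$, and put $\varepsilon=C_1\beta^2z^{-3}\lambda_k^{-3/4}$.
\begin{enumerate}
\item If $M_k(\beta u_kz)>z+\varepsilon$, then $m(\beta)\ge z$.
\item If $M_k(\beta u_kz)<z-\varepsilon$, then $m(\beta)\le z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $h>0$ be so small that the assumed inequality still holds with $h+\beta u_kz$ in place of $\beta u_kz$. For $j\ge k$ put $h_j=h+\beta u_jz$, so that $h_j=h_{j+1}+a_jz$. By \eqref{Eq:Scales}, $1+1/h_{j+1}\le3\lambda_j^{1/12}/z$. So Corollary \ref{C:char} applies to $Q=\beta J_j$ and $K=\beta K_j$ at the point $h_{j+1}$, with error
\[
\varepsilon_j=C\beta^2z^{-3}\lambda_j^{-3/4}.
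\]
Choose $C_1$ so that $\sum_{j\ge k}\varepsilon_j\le\varepsilon$.

In case (1), induction gives $M_j(h_j)-z>\sum_{i\ge j}\varepsilon_i$ for all $j\ge k$. Hence $M(h)\ge z$. In case (2), it gives $M_j(h_j)-z<-\sum_{i\ge j}\varepsilon_i$, and hence $M(h)\le z$. Now let $h\downarrow0$.
\end{proof}

Suppose first that $\beta_c<\beta\le2$. There is a $k$ with $\beta\in I_k\setminus I_{k+1}$. Put $\varphi=-\Phi_k(\beta)$, so that
\[
\tfrac14\lambda_k^{-1/12}\le\delta_k<\varphi\le2 .
\]
Both $\beta$ and $\beta_c$ lie in $I_k$, where $|\Phi_k'+1|\le1/10$. With \eqref{Eq:Crit}, this gives
\begin{equation}\label{Eq:phi}
0.8\,(\beta-\beta_c)\le\varphi\le1.2\,(\beta-\beta_c).
\end{equation}
For $z\ge\varphi/5$, the error in Lemma \ref{L:prop} satisfies
\[
\varepsilon\le C\varphi^{-3}\lambda_k^{-3/4}\le C\lambda_k^{-1/3}\varphi^2 .
\]

Take $z=\varphi/5$. By \eqref{Eq:State}, $\beta u_kz\ge H_k(z)+\varphi^2/10$. Then \eqref{Eq:Basic} gives
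\[
M_k(\beta u_kz)\ge z+e^{-4}\varphi^2/10>z+\varepsilon,
\]
so $m(\beta)\ge\varphi/5$.

If $\varphi\le1/16$, take $z=8\varphi$. By \eqref{Eq:State}, $\beta u_kz\le H_k(z)-8\varphi^2$. Then \eqref{Eq:Basic} gives
\[
M_k(\beta u_kz)\le z-8e^{-4}\varphi^2+\lambda_k^{-3}<z-\varepsilon,
\]
so $m(\beta)\le8\varphi$. If $\varphi>1/16$, then trivially $m(\beta)\le16\varphi$. In view of \eqref{Eq:phi}, this proves the last claim of Theorem \ref{T:exp}.

Suppose finally that $\beta>2$. Let $k$ be the least index with $\beta\le\lambda_k^{1/4}$. If $k=0$, then $\beta u_k=\beta>2$. If $k\ge1$, then $\beta u_k\ge\lambda_{k-1}^{1/4-1/12}>2$ by \eqref{Eq:Scales}. Take $z=1/2$, so that $\varepsilon\le8C_1\lambda_k^{-1/4}$. Since $N\ge1$,
\[
M_k(\beta u_k/2)\ge1-e^{-1}>\tfrac12+\varepsilon .
\]
Lemma \ref{L:prop} gives $m(\beta)\ge1/2$.

We have shown that $m(\beta)>0$ for every $\beta>\beta_c$. The existence of an infinite cycle is a translation invariant event, so by ergodicity it has probability one. This is part (2) of Theorem \ref{T:sharp}. \qed

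\end{document}
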